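\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsfonts,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathfrak C}
\newcommand{\B}{\mathcal B}
\newcommand{\FF}{\mathbb F}
\newcommand{\val}{{\rm val}}
\newcommand{\pf}{\noindent{\bf Proof.} \ }
\newcommand{\qed}{\ \ \ $\Box$\medskip}

\title{An algebraic characterization of coNP by finitely presented
simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated group has its word problem in coNP iff it
embeds into a finitely presented simple group in which every non-trivial word,
when added as a relator, kills the generators with polynomial area. The simple
group can be chosen to have a coNP-complete word problem. The characterization
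extends to general co-nondeterministic time bounds. The proof builds the
verification of inequalities into a minimal subshift of finite type, and uses
a Thompson-like group over that subshift.
\end{abstract}

\section{Introduction}

Some algorithmic properties of a finitely generated group can be read off from
the groups into which it embeds. By Higman's theorem \cite{Hig}, the word
problem is recursively enumerable iff the group embeds into a finitely
presented group. Birget, Ol'shanskii, Rips and Sapir \cite{BORS} refined this
to nondeterministic time: the word problem is in NP iff the group embeds into
a finitely presented group with polynomially bounded isoperimetric function.
Their condition bounds the size of the natural certificate for $w=1$, namely a
van Kampen diagram.

For co-nondeterministic time the known results are examples. Birget
\cite{BiCirc} constructed a finitely presented group, and a finitely generated
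simple group, with coNP-complete word problems. He later proved \cite{Bi2V}
that the Brin-Thompson groups $kV$ ($k\ge2$), which are finitely presented and
simple, also have coNP-complete word problems. Without time bounds there is a
characterization. Improving on Boone and Higman \cite{BH} and Thompson
\cite{Th}, a recent preprint of OpenAI \cite{OAI} proves the Boone-Higman
conjecture: a finitely generated group has a decidable word problem iff it
embeds into a finitely presented simple group. That theorem gives no bound on
the complexity of the simple group.

In this paper we prove the coNP counterpart of the theorem of \cite{BORS}.
Kuznetsov \cite{Kuz} observed that a finitely presented simple group has a
natural certificate for $w\ne1$, namely a derivation that $w=1$ makes the
group trivial. We measure its size as follows.

\begin{defn}
Let $S=\langle Z:R\rangle$ be a finitely presented simple group. The {\em
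Kuznetsov function} $K_S(n)$ is the least $N$ such that, for every word $w$
with $|w|\le n$ and $w\ne1$ in $S$, every generator has area at most $N$ in
the presentation $\langle Z:R\cup\{w\}\rangle$.
\end{defn}

Here the {\it area} of a word is the least number of conjugates of relators
and their inverses whose product is freely equal to it. A change of finite
presentation replaces $K_S(n)$ by at most $cnK_S(cn)$, for a constant $c$. So
having a polynomially bounded Kuznetsov function is a property of the group.

The difficulty in bounding $K_S$ is that a non-trivial word can have trivial
subwords, and these need not have short proofs of triviality. The collapse has
to be derived without proving any of these equalities. Accordingly, our
construction uses certified inequalities only.

\bigskip
\noindent{\bf Background and notation}
\medskip

Let $\C=\{0,1\}^\omega$. We identify a finite binary word $\alpha$ with the
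{\it cone} $\alpha\C$. The Thompson group $V$ consists of the homeomorphisms
of $\C$ that are locally prefix replacements, and $kV$ is the analogous group
on $\C^k$. For a non-empty clopen set $O\subseteq\C$, the subgroup $V_O$ of
elements supported in $O$ is isomorphic to $V$. The exchange of two disjoint
cones is written $(\alpha\ \beta)$. For a group $\Gamma$, the {\it labeled
Thompson group} is $V(\Gamma)=C(\C,\Gamma)\rtimes V$, where $C(\C,\Gamma)$ is
the group of locally constant maps. We write $\gamma_O$ for the map with value
$\gamma$ on $O$ and 1 elsewhere, and $\gamma$ for $\gamma_{\C}$.
We use the following known facts.

\medskip
\noindent{\bf (F1)} $V$ is finitely presented, is generated by the exchanges
of cones, and has $H_1(V)=H_2(V)=0$ \cite{SW}. Its isoperimetric function is
polynomially bounded \cite{Guba}. Word length and table size in $V$ are
polynomially related \cite[Theorem 3.8]{BiThomps}.

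\noindent{\bf (F2)} $kV$ is finitely presented \cite{HM}, and its word problem
is in coNP \cite{Bi2V}.

\noindent{\bf (F3)} If $\Gamma$ is finitely presented then so is $V(\Gamma)$
\cite{Th,WWZZ}.

\noindent{\bf (F4)} Let a finitely generated group $\Gamma$ act minimally on a
non-empty subshift $X$, and suppose the action is {\it topologically free},
i.e., no $\gamma\ne1$ fixes a non-empty open set pointwise. Let $S(X)$ be the
group of homeomorphisms of $X\times\C$ that are locally of the form
$(x,\alpha\xi)\mapsto(\gamma x,\beta\xi)$. Then $S(X)$ is simple and
$H_2(S(X))=0$.

\medskip
Fact (F4) combines results of Matui and Li. The group $S(X)$ is the
topological full group of the product of $\Gamma\ltimes X$ with the groupoid
of the one-sided 2-shift. This product is minimal, essentially principal and
purely infinite. Its homology vanishes, by the K\"unneth formula
\cite[Theorem 2.4]{Mat16}, because that of the second factor does
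\cite{Mat12}. Hence its full group is acyclic \cite[Corollary D]{Li}, and the
commutator subgroup of the full group is simple \cite[Theorem 4.16]{Mat15}.

Time bounds $T$ are non-decreasing, with $T(n)\ge n$, and estimates are meant
for $n\ge2$. The letter $c$ stands for constants that depend on the groups and
may change from line to line.

\bigskip
\noindent{\large\bf Main results}

\begin{thm}\label{main1}
For a finitely generated group $G$ the following are equivalent.

\noindent{\rm(1)} The word problem of $G$ is in {\rm coNP}.

\noindent{\rm(2)} $G$ embeds into a finitely presented simple group whose
Kuznetsov function is polynomially bounded.

\noindent{\rm(3)} $G$ embeds into a finitely presented simple group whose word
problem is {\rm coNP}-complete with respect to polynomial-time many-to-one
reduction.

\noindent Moreover, one simple group can be chosen for both {\rm(2)} and
{\rm(3)}.
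\end{thm}

\begin{thm}\label{main2}
Let $G$ be a finitely generated group whose word problem is decidable and lies
in {\rm coNTime}$(T)$. Then $G$ embeds into a finitely presented simple group
$S$ with
\[ K_S(n)\le T(n^c)^c . \]
If $G$ is finitely presented, $S$ can be chosen with $K_S(n)\le T(cn)^c$.

Conversely, the word problem of any finitely generated subgroup of a finitely
presented simple group $S$ lies in {\rm coNTime}$((n+K_S(cn))^c)$.
\end{thm}

Thus every group with word problem in coNP lies in a single group that has the
properties of both examples of \cite{BiCirc}. Theorem \ref{main2} is a
quantitative form of the theorem of \cite{OAI}, which our proof does not use.
We do not know whether the bound $T(cn)^c$ holds for all finitely generated
$G$. We also leave open the conjecture of \cite{BiCirc} that the particular
simple group constructed there is finitely presented.

\bigskip
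\noindent{\large\bf Overview of the paper}
\medskip

\noindent$\bullet$ {\bf Step 1} (Section 2): We embed $G$ into a finitely
presented group $H$, keeping short certificates for inequalities. This is
Higman's rope trick \cite{Hig}, applied to a point stabilizer in $kV$.

\noindent$\bullet$ {\bf Step 2} (Section 3): We construct a minimal subshift
of finite type $X$ over a group $\Gamma\supseteq H$. Each of its patterns has
a certificate, and the rules of $X$ force the pattern to occur next to every
copy of its certificate. Using one relation for each inequality goes back to
\cite{BH}. Subshifts defined by walking automata are due to Salo and
T\"orm\"a \cite{ST}. Fixed-point constructions of minimal subshifts of finite
type appear in \cite{DR}, and \cite{OAI} also uses a fixed-point argument.

\noindent$\bullet$ {\bf Step 3} (Section 4): We show that $S(X)$ is finitely
presented. The automaton of Step 2 is used again, to derive infinitely many
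commutation relations from finitely many. The last part follows the classical
centrality argument for Steinberg groups \cite[\S5]{Mil}.

\noindent$\bullet$ {\bf Step 4} (Section 5): We turn the forcing of Step 2
into van Kampen diagrams of polynomial area, and prove the main theorems.

\section{A Higman embedding that preserves witnesses}

A {\it witness system} for a finitely generated group is a polynomial-time
decidable relation between words and strings, such that a word is non-trivial
iff some string (a {\it witness}) is related to it. The system has {\it size}
$T$ if every non-trivial word of length $\le n$ has a witness of length
$\le T(n)$. A group with word problem in coNTime$(T)$ has a witness system of
size $O(T)$.

\begin{lem}\label{freeprod}
If $G$ has a witness system of size $T$ and $F$ is free, then $G*F$ has a
witness system of size $T(n)^c$, uniformly in the rank of $F$.
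\end{lem}
\pf The {\it $G$-part} of a word is obtained by deleting the letters of $F$.
By the normal form theorem and induction on the number of these letters,
$w=1$ iff the following holds.

\smallskip
$(*)$ The $G$-part of $w$ is trivial, and the letters of $F$ in $w$ can be
matched in non-crossing pairs of mutually inverse letters, so that each pair
encloses a subword with trivial $G$-part.
\smallskip

A witness for $w$ consists of witnesses for the $G$-parts of some subwords.
The verifier declares all other $G$-parts trivial and checks, by dynamic
programming, that $(*)$ fails. Declaring too many words trivial only makes
$(*)$ easier to satisfy, so only non-trivial words are accepted. If $w\ne1$,
it suffices to supply witnesses for all the non-trivial $G$-parts. \qed

\begin{lem}\label{machine}
Let $G$ be recursively presented on a finite generating set $A$. There exist
$k\ge2$, a finitely generated free group $F$, and homomorphisms
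$\rho:F\to kV$ and $\eta:F\to F(A)$ with the following properties, where
$\omega_0=(0^\omega,\dots,0^\omega)$ and $\Omega_0=\rho(F)\omega_0$.

\noindent{\rm(a)} $\eta$ maps the stabilizer of $\omega_0$ onto the kernel of
$F(A)\to G$.

\noindent{\rm(b)} In polynomial time one can decide whether a point $\omega$
with eventually zero coordinates lies in $\Omega_0$, and if so compute a word
$\val(\omega)$, such that $\val(\rho(f)\omega_0)=\eta(f)$ in $G$ for all
$f\in F$.
\end{lem}
\pf We view such a point as the contents of $k$ stacks. Symbols are coded by
finite maximal prefix codes, with the blank coded by 0. One stack holds the
state, and the start state is the blank. An instruction that replaces given
top segments of the stacks by others is realized by the involution in $kV$
that exchanges the two corresponding boxes. We make the boxes disjoint by
using intermediate states.

One stack, the {\it port}, holds a reduced word over $A^{\pm1}$. We code each
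of its symbols relative to the symbol above it, with no code word for a
canceling letter. Then left multiplication of the port by $a\in A$ is an
element $T_a$ of $kV$.

Take a nondeterministic stack machine that starts with empty stacks and can
reach its final state with output $r$ (last letter on top) exactly when $r=1$
in $G$. Let each of its instructions push its own name onto a history stack.
Add a loop at the final state, in two phases. In the first phase the letters
of the output are moved one by one to an auxiliary stack. Moving a letter $a$
requires the port to hold the word $a$, and empties the port. In the second
phase the letters are moved back, and the final state is re-entered. Each
phase ends when the stack it takes letters from is empty, and the loop is
entered only with an empty auxiliary stack. All instructions, except those
that move a letter in the first phase, require an empty port.

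Let $F$ be free on the instructions and the $T_a$. Let $\eta$ send $T_a$ to
$a$ and the instructions to 1. Because of the history, an instruction of the
original machine can be undone only if it was the last one executed. So
$\Omega_0$ consists of the configurations reached by a genuine computation,
possibly followed by part of the loop, with an arbitrary reduced word in the
port. This is checked in polynomial time by replaying the history.

Let $\val(\omega)$ be the word in the port, followed in the first phase of the
loop by the word on the auxiliary stack. In $G$, this value is multiplied by
$a$ under $T_a$ and is preserved by every instruction. (At the end of the
first phase we use $r=1$.) This proves (b), and shows that $\eta(f)=1$ in $G$
if $f$ fixes $\omega_0$. Conversely, let $r=1$ in $G$. Generate $r$, go round
the loop while feeding the letters of $r$ into the port, and undo the
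computation. The resulting $f$ fixes $\omega_0$, and $\eta(f)=r$. \qed

\begin{pro}\label{higman}
A finitely generated, recursively presented group $G$ with a witness system of
size $T$ embeds into a finitely presented group $H$ with a witness system of
size $T(n^c)^c$.
\end{pro}
\pf Let $Q=kV\times F$ act on $\C^k$ through its first factor, and identify
$F$ with the subgroup $\{(\rho(f),f)\}$. Let $\Omega=Q\omega_0$, and let $Q_0$
be the stabilizer of $\omega_0$.

The group $Q_0$ is finitely generated. Indeed, choose $h_i\in kV$ that acts on
coordinate $i$ only and replaces the prefix 0 by 00. An element of $kV$ that
fixes $\omega_0$ agrees near $\omega_0$ with an element of
$\langle h_1,\dots,h_k\rangle$. An element that is the identity near
$\omega_0$ is conjugate, by a power of $h_1\cdots h_k$, to one supported
outside the box $0\times\dots\times0$. Those elements form a copy of $kV$.

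So $Q_1=\langle Q,x:[x,Q_0]=1\rangle$ is finitely presented. It equals
$F(\Omega)\rtimes Q$, where $F(\Omega)$ is free on the elements
$x_{q\omega_0}=qxq^{-1}$. Put
\[ L=\langle F,\,xFx^{-1}\rangle=N\rtimes F,\qquad
N=\langle x_\omega x_{\omega'}^{-1}:\omega,\omega'\in\Omega_0\rangle . \]
Define $\nu:F(\Omega)\to G$ by $\nu(x_\omega)=\val(\omega)^{-1}$ on
$\Omega_0$, and $\nu(x_\omega)=1$ elsewhere. On $N$, the map $\nu$ is
invariant under conjugation by $F$. Hence it extends to a homomorphism
$\psi:L\to G$ with $\psi(f)=1$ and $\psi(xfx^{-1})=\eta(f)$ for $f\in F$.
Consider the HNN extension
\[ H=\langle Q_1\times G,\ s\ :\ s^{-1}ls=l\,\psi(l)\ \ (l\in L)\rangle . \]
It suffices to impose the relation for the finitely many generators of $L$.
If $f$ fixes $\omega_0$ then $f=xfx^{-1}$ in $Q_1$, so these relations imply
$\eta(f)=1$. By Lemma \ref{machine}(a) the relators of $G$ can be omitted, and
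$H$ is finitely presented.

The kernel of the retraction $H\to Q_1$ is generated by $G$ and the elements
$s_q=qsq^{-1}$ ($q\in Q_1$), with the defining relations
$s_{ql}=s_q\psi(l)$. Write $q=q'\phi$ with $q'\in Q$ and $\phi\in F(\Omega)$.
Let $f$ be the second component of $q'$, viewed in the subgroup $F$, and put
$\sigma(q)=\nu(f\phi f^{-1})$. Then $\sigma(ql)=\sigma(q)\psi(l)$, as one
checks separately for $l\in F$ and $l\in N$. So the kernel is the free product
of $G$ with the free group on the elements $y_{qL}=s_q\sigma(q)^{-1}$, one for
each coset $qL$.

From a word for $q$ we can compute $q'$, $\phi$ and a word for $\sigma(q)$ in
polynomial time. We can also decide whether $\phi\in N$: the reduced word of
$\phi$ must be a product of pairs $x_\omega x_{\omega'}^{-1}$ with
$\omega,\omega'\in\Omega_0$. Membership of $q'$ in $F$ is an equality in $kV$.
By (F2), the statements $q\ne1$ and $q\notin L$ therefore have witnesses of
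polynomial length.

Let $w$ be a word for an element of $H$. If its image in $Q_1$ is non-trivial,
we use a witness for that. Otherwise we rewrite $w$ as a word of polynomial
length over $A$ and letters $y_{q_1L},\dots,y_{q_mL}$. The witness then
consists of:
\begin{itemize}
\item a partition of $\{1,\dots,m\}$;
\item witnesses that $q_iL\ne q_jL$ whenever $i,j$ are in different classes;
\item a witness (Lemma \ref{freeprod}) for the word obtained by identifying
the letters within each class.
\end{itemize}
This identification is a homomorphism, so the witness proves $w\ne1$. If
$w\ne1$, the partition by cosets yields such a witness. \qed

\section{A minimal subshift of finite type}

In Sections 3 to 5, $H$ is a finitely presented group with a witness system of
size $T$. Let
\[ B=\{d_0,d_1,\$,a,b,e,e',z\},\qquad P=H*F(B)*\langle\tau\rangle . \]
The letters $d_0,d_1,\$$ are the {\it code letters}, and elements of $P$ are
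{\it nodes}. Let $\FF$ be the free group on the generators of $P$, and let
$\pi$ be the retraction of $\FF$, or of $P$, onto $F(B)$. By Lemma
\ref{freeprod}, $P$ has a witness system of size $T(n)^c$.

A {\it flow} on $F(B)$, or on a coset $vF(B)$, is a map $\lambda$ to
$B^{\pm1}$ such that for all $v$ and all letters $d$, exactly one of
$\lambda(v)=d$ and $\lambda(vd)=d^{-1}$ holds. Following
$v,\,v\lambda(v),\dots$ spells an infinite reduced word, the {\it stack} at
$v$. The stack at one node determines the flow, and can be any infinite
reduced word. If $\lambda(v)\ne d$, the stack at $vd$ is $d^{-1}$ followed by
the stack at $v$. Flows on other free groups are defined in the same way.

A {\it coloring} $y=(\lambda,\mu)$ of $P$ consists of a flow $\lambda$ on
every coset $vF(B)$ and a map $\mu:P\to\{0,1\}$. We call $y(v)$ the {\it
color} of $v$, and say that $v$ is {\it marked} if $\mu(v)=1$.

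\subsection{The automaton and the subshift}

Fix a deterministic Turing machine $M$, to be chosen in Section 3.2. Its
inputs begin with a list of {\it entries} $(p,\chi)$, where $p\in\FF$ and
$\chi$ is a color. A {\it record} is an accepting computation of $M$, written
configuration by configuration in blocks over $\{d_0,d_1\}$ of a fixed length
$\ge2$, and followed by \$. A node is {\it active} if its stack begins with a
record.

We define a finite automaton with heads $0,\dots,4$ that walk on a colored
copy of $P$. Its transitions are called {\it symbols}. A symbol has a source
state, a target state, and for each head $i$ an instruction of this form: move
from $v$ to $v\delta$, where the word $\delta$ depends only on $\lambda(v)$;
test that the color of $v\delta$ lies in a given set; then either halt or
continue as some head $i'$. Unless stated otherwise, the test is void and
$i'=i$. The start state is $q_0$. The {\it start position at} $g$ has heads
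$0,1$ at $g\tau$ and heads $2,3,4$ at $g$. The finite set $\Sigma$ of symbols
has three parts.

\medskip
\noindent$\bullet$ {\it Main symbols.} Head 0 does not move. Heads $2,3,4$
move only forward along the stack of $g$. They read by testing for a code
letter named in the symbol, and they test every node they move to. First,
heads 2 and 3 check deterministically that $g$ is active, by the usual one-way
comparison of consecutive configurations. Next, head 4 passes over any number
of entries in the input of the record. It reads the next entry $(p,\chi)$
while head 1 spells $p$. A last symbol tests that the color under head 1 is
{\it not} $\chi$, and halts all heads.

\noindent$\bullet$ {\it Escape symbols.} There are two further states,
$\infty$ and $\star$. Choose distinct positive integers $k(i,q)$ for all heads
$i$ and all states $q$. Put $e_v=e$ if $\lambda(v)\ne e$, and $e_v=e'$
otherwise. For every state $q$, the symbol ${\sf esc}_q$ leads from $q$ to
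$\infty$ and moves head $i$ from $v$ to $ve_vb^{k(i,q)}$. The symbols
{\sf step} and {\sf read} lead from $\infty$ to $\infty$. The first moves
every head by $a$. The second tests that every head is on a marked node, and
halts all heads.

\noindent$\bullet$ {\it Free symbols.} These are all the symbols with source
$\star$ in which each move is a fixed generator, its inverse, or 1. Their
targets, tests and continuations are arbitrary.

\medskip
After ${\sf esc}_q\,{\sf step}^j$, a head $i$ that was at $v$ is at a node
whose stack is
\begin{equation}\label{push}
a^{-j}\,b^{-k(i,q)}\,e_v^{-1}\cdot(\mbox{stack at }v).
\end{equation}
So this node determines $j$, $i$, $q$ and $v$.

A {\it run at} $g$ is a word over $\Sigma$ that begins in state $q_0$, has
matching consecutive states, does not continue after halting, and passes all
tests when executed from the start position at $g$. Runs contain no free
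symbols. A {\it violation} is a run that halts. There is no violation made of
main symbols iff $y(g\tau p)=\chi$ for every active $g$ and every entry
$(p,\chi)$ of its record.

Let $\Gamma=F(\Sigma)\times P$. A point of $X$ assigns to each
$(t,v)\in\Gamma$ a letter $\ell(t)\in\Sigma^{\pm1}$, a color $y(v)$, and bits
$\Phi_0(t,v),\dots,\Phi_4(t,v)$, subject to the following rules.

\medskip
\noindent{\bf(X1)} $\ell$ is a flow on $F(\Sigma)$, and $y$ is a coloring of
$P$. The stack of $\ell$ at $t$ is called the {\it tape} at $t$.

\noindent{\bf(X2)} If $\ell(t)\notin\Sigma$ then $\Phi_i(t,v)=0$. Suppose
$\ell(t)=s\in\Sigma$, and $s$ moves head $i$ from $v$ to $v'$. Then
$\Phi_i(t,v)=1$ iff $v'$ passes the test and one of the following holds: the
head halts; or it continues as head $i'$, the letter $\ell(ts)$ is a symbol
whose source is the target of $s$, and $\Phi_{i'}(ts,v')=1$.

\noindent{\bf(X3)} If $\ell(t)$ is a symbol with source $q_0$ and
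$(v_0,\dots,v_4)$ is a start position, then $\Phi_i(t,v_i)=0$ for some $i$.

\medskip
These rules are local, so $X$ is a subshift of finite type, on which $\Gamma$
acts by left translation.

The colorings of points of $X$ are exactly the colorings without violation.
Indeed, every word over $\Sigma$ begins the tape at some $t$, so a violation
contradicts (X2) and (X3). Conversely, given a coloring without violation,
take any $\ell$, and put $\Phi_i(t,v)=1$ iff the recursion (X2) ends with
value 1 after finitely many steps. Note that (X2) does not determine $\Phi_i$
when the recursion is infinite. The escape symbols will serve to reproduce
such values with a finite tape.

\subsection{Tables}

A {\it table} $\theta$ consists of a finite subtree $D\ni1$ of the Cayley tree
of $\FF$; for each $g\in D$, a bit $\mu_g$ and an infinite reduced word
$\xi_g$ over $B^{\pm1}$ that ends in $z^{\infty}$ or $z^{-\infty}$; and a list
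of witnesses for inequalities in $P$. The {\it entries} of $\theta$ are the
pairs $(g,\chi_g)$, where $\chi_g$ consists of the first letter of $\xi_g$ and
the bit $\mu_g$. The table is written as a string that begins with its
entries. A word $g$ is {\it marked} if $\mu_g=1$, and is a {\it gate} if
$g,g\tau\in D$. The table is {\it valid} if the following hold.

\medskip
\noindent{\bf(T1)} The exponent sum of $\tau$ is non-negative on $D$, and
positive on the marked words.

\noindent{\bf(T2)} Let $g,g'\in D$ and $f=\pi(g^{-1}g')$. If
$\xi_g\ne f\xi_{g'}$ (after free reduction), the table has a witness for
$g'\ne gf$. If $\mu_g\ne\mu_{g'}$, it has a witness for $g\ne g'$.

\noindent{\bf(T3)} If $\xi_g$ begins with a code letter $d$, then $gd\in D$.
If $g$ is a gate and $\xi_g$ begins with a record, then for each entry
$(p,\chi)$ of that record, $(g\tau p,\chi)$ is an entry of $\theta$.

\noindent{\bf(T4)} Let $g$ be a gate. Consider a run at $g$ that has reached
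the state $\infty$ without halting, with its heads at the words
$m_0,\dots,m_4$. If $\pi(m_0)$ is the image under $\pi$ of a marked word, then
for some $i$ the table has witnesses that $m_i$ differs from every marked
word.

\medskip
In (T4) the runs are computed from the stacks $\xi$; this is possible because
(T3) keeps head 1 in $D$ until the first escape symbol. There are polynomially
many choices for the main part of the run. The rest of the run is determined
by the positive word $\pi(g\tau)^{-1}\pi(m_0)$. So (T4) concerns polynomially
many runs.

Validity depends on $M$. One algorithm decides it from $\theta$ and a
description of $M$, in time polynomial in $|\theta|$ for each fixed $M$. By
the recursion theorem, there is a machine $M$ that first prints its own
description and then runs this algorithm. We fix this $M$. It accepts exactly
the valid tables, and the record of a valid table $\theta$ has length
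polynomial in $|\theta|$.

\begin{lem}\label{nonempty}
$X$ is non-empty.
\end{lem}
\pf We construct a coloring without violation. The cosets of $P_0=H*F(B)$ are
the vertices of a tree, whose edges are the pairs $(g,g\tau)$. A valid table
{\it placed at} $h\in P$ {\it occupies} the cosets of $P_0$ that meet $hD$.
They form a finite subtree, and each edge of this subtree comes from a gate of
$D$. We color these cosets as follows. The node $hg$ gets the stack $\xi_g$,
the remaining cosets of $F(B)$ get arbitrary flows, and exactly the nodes $hg$
with $\mu_g=1$ are marked. By (T2) this is consistent with all the entries. By
(T1), the coset $hP_0$ has no marks and $h\tau^{-1}P_0$ is not occupied.

The {\it trivial table} has $D=\{1\}$, $\xi_1=z^\infty$ and $\mu_1=0$. Place
it at 1. Then, in stages, treat each edge $(g,g\tau)$ that has just one end in
an occupied coset. If that end is $g\tau$, place the trivial table at $g$. If
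that end is $g$, place at $g\tau$ the input of the record of $g$ when $g$ is
active, and the trivial table otherwise. Each new table lies beyond its edge,
so in the limit every coset is occupied exactly once.

Consider the runs at a node $g$. If the edge $(g,g\tau)$ lies within one
table, then (T3) excludes violations by main symbols, and (T4) excludes those
ending in {\sf read}. If a table was placed at $g$ because of this edge, then
$g$ is not active, and head 2 stays in $gP_0$, which has no marks. If a table
was placed at $g\tau$ because of this edge, then the entries of the record of
$g$ (if any) are satisfied, and head 0 stays in $g\tau P_0$, which has no
marks. In no case is there a violation. \qed

\subsection{Forcing a pattern}

A {\it basic set} is a subset of $X$ obtained by prescribing one value
$\ell(t)$, $y(v)$ or $\Phi_i(t,v)$. Let $\B$ be the finite Boolean algebra
generated by the basic sets at the points of a ball around 1 in $\Gamma$. We
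take the ball large enough to contain the instances of all the rules at 1. A
{\it local set} is a set $\gamma A$ with $A\in\B$. It is {\it named} by a pair
$(\gamma,A)$ with $\gamma\in F(\Sigma)\times\FF$. A {\it renaming} replaces
$(\gamma\delta,A)$ by $(\gamma,\delta A)$, where $\delta$ is a generator or
its inverse and $\delta A\in\B$. Thus no relation of $H$ is used in handling
names.

We need to record how inclusions between local sets follow from the rules. A
{\it deduction} of $E\subseteq A$ is defined by induction on its depth.

\smallskip
\noindent$\bullet$ Depth 0: a chain
$E=A_0\subseteq A_1\subseteq\dots\subseteq A_r=A$, in which any two
consecutive sets are named in a common translate $\gamma\B$.

\noindent$\bullet$ Depth $d+1$: a sequence $X=A_0,A_1,\dots,A_r=A$ with the
following data for each $j$. There are local sets $C$, named in a common
translate with $A_j$ and $A_{j+1}$, such that $A_j$ and $A_{j+1}$ agree on the
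intersection of these $C$. For each $C$ there is a deduction of $E\subseteq C$
of depth $\le d$.

\smallskip
\noindent Renamings are allowed between steps. The {\it size} of a deduction
is its total written length, including all names and renamings.

For example, $\ell(ts)=s'$ implies $\ell(t)=s$ when $s'\ne s^{-1}$. So a value
of $\ell$ determines $\ell$ along every reduced path that ends with the
corresponding edge, by deductions of depth 0. The same holds for $\lambda$.

\begin{pro}\label{force}
Let $x\in X$. Let at most $n+1$ points of $\Gamma$, and an element $\gamma$,
be given by words of length $\le n$. There is a local set $E$ that meets every
$\Gamma$-orbit and has the following properties.

\noindent{\rm(a)} For every basic set $A$ at one of the given points,
whichever of $A$ and $X\setminus A$ contains $x$ also contains $E$.

\noindent{\rm(b)} If $\gamma\ne1$, there is a local set $A$ with
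$E\subseteq A$ and $E\subseteq\gamma^{-1}(X\setminus A)$.

\noindent All these inclusions have deductions of depth $\le3$ and size
$\le T(cn)^c$.
\end{pro}
\pf Let $y=(\lambda,\mu)$ be the coloring of $x$, and write
$\gamma=(\gamma_\Sigma,\gamma_P)$. We cut off the tape and the stacks of $x$,
and describe the result by a valid table.

\medskip
\noindent{\it 1. The tape.} Let $t_*$ be the word formed by the first $n+1$
letters of the tape at 1, and let $s_*$ be its last letter. From each given
point the tape reaches $t_*$, through $s_*$, in at most $2n+1$ steps. Apply
(X2) along this path to each $\Phi_i(t,v)$ at a given point. The value may be
decided on the way. If it is not, then $s_*$ is a symbol, with target $q_*$
say, and the value equals $f(i',v')$ for some head $i'$ and word $v'$, where
\[ f(i',v')=1\quad\mbox{iff}\quad\ell(t_*)\mbox{ is a symbol with source }q_*
\mbox{ and }\Phi_{i'}(t_*,v')=1 . \]
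We call such a pair $(i',v')$ a {\it survivor}.

Collect the words for the given nodes of $P$, for all the nodes visited in
these computations, and for $g_0=1$ and $g_1=\gamma_P^{-1}$. They have length
$O(n)$. Translate $x$ and these words by $\tau^N$, for a suitable $N=O(n)$,
and conjugate $\gamma$ accordingly. Then, in the subtree $D_0$ spanned by 1
and these words, every vertex other than 1 has positive exponent sum in
$\tau$. Let $m$ be the greatest length in $D_0$, and put $R=6m$ and $J=2R+1$.

\medskip
\noindent{\it 2. The stacks.} Each coset of $F(B)$ in $P$ has a unique
shortest element. Keep the first $R$ letters of the stack at that element, and
continue with $z^\infty$ or $z^{-\infty}$. This defines new flows $\lambda'$.
At a node of length $l<R$, the new stack consists of a non-empty prefix of the
old stack, of length $\le l+R$, followed by $z^{\pm\infty}$.

For each gate $g$ of $D_0$ that is active for $\lambda'$, adjoin the subtree
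$g\tau D'$, where $D'$ belongs to the input $\theta'$ of the record at $g$.
Call the result $D_1$. Such a record has length $\le m+R$, so the words of
$D_1$ have length at most $m+1+(m+R)/2<R$. The node $g$ is also active for
$\lambda$, with the same record. Since $y$ has no violation, $y$ agrees with
the entries of $\theta'$ on $g\tau D'$.

\medskip
\noindent{\it 3. The marks.} For a survivor $(i,v)$ put
$m(i,v)=ve_vb^{k(i,q_*)}a^J$. Let $\mu'$ mark exactly the following nodes:
\begin{itemize}
\item the {\it old marks}, i.e., the nodes of $D_1\setminus\{1\}$ that are
marked in $y$;
\item the {\it new marks}, i.e., the nodes $m(i,v)$ for the survivors with
$f(i,v)=1$;
\item the node $g_0e^J$, if $\gamma_P\ne1$.
\end{itemize}
Let $y'=(\lambda',\mu')$. By (\ref{push}), the node $m(i,v)$ determines $i$
and $v$. It is not in $D_1$, since its stack begins with more than $2R$
letters $a^{-1}$. The nodes $g_0e^J$ and $g_1e^J$ have length $>R$, and their
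letter is $e^{-1}$. Consequently:
\begin{itemize}
\item $y'=y$ on $D_1\setminus\{1\}$;
\item $\mu'(m(i,v))=f(i,v)$ for every survivor;
\item if $\gamma_P\ne1$, then $\mu'(g_0e^J)=1$ and $\mu'(g_1e^J)=0$.
\end{itemize}

\noindent{\it 4. The table.} Enlarge $D_1$ to a subtree containing $g_0e^J$,
$g_1e^J$ and all the $m(i,v)$. Then close it under the first half of (T3),
using $\lambda'$. This adds only edges of $F(B)$, so the resulting tree $D$
has the same gates as $D_1$. Give each word of $D$ its stack and its mark in
$y'$. Conditions (T1) and (T2) hold, once the required witnesses are included.

The second half of (T3) holds at the gates of $D_0$ by construction. Any other
gate is the translate of a gate $p$ of an adjoined table $\theta'$. Since
$\theta'$ is valid, its entries determine the stack at $p$ up to the first
non-code letter. So the translate is active iff $p$ is, with the same record,
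and (T3) is inherited from $\theta'$. The witnesses required by (T4) exist by
the following claim.

\medskip
\noindent{\sc Claim:} At a gate $g$ of $D$, the coloring $y'$ has no violation
that ends in {\sf read}.

\smallskip
\noindent Proof of the Claim: Suppose that
$\omega\,{\sf esc}_q\,{\sf step}^j\,{\sf read}$ is one. During its main part,
each head is in $D_1$, or at a node of the stack of $g$ that carries a code
letter. At these nodes $\lambda'=\lambda$. By (\ref{push}), the escape symbols
then make the same moves in $y$ as in $y'$. So $\omega\,{\sf esc}_q\,{\sf
step}^j$ is also a run in $y$, with the same positions. By (\ref{push}) again,
no head ends at $g_0e^J$.

If $j\ne J$, no head ends at a new mark. Then all heads end at old marks, and
we have a violation in $y$, which is impossible.

If $j=J$, all heads end at new marks. Then (\ref{push}) gives $q=q_*$ and
$f(i,v_i)=1$ for all $i$, where $v_i$ is the position of head $i$ after
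$\omega$. In $x$, the tape at $t_*\omega^{-1}$ begins with $\omega\,\ell(t_*)$.
By (X2), all five bits $\Phi_i$ at $t_*\omega^{-1}$ and the start position at
$g$ equal 1. This contradicts (X3), and proves the Claim.

\medskip
So we have a valid table $\theta$. It involves polynomially many words, each
of length $O(n)$. Hence $\theta$ and its record have length $\le T(cn)^c$.

\medskip
\noindent{\it 5. The set $E$.} Let
$\sigma=t_*\,{\sf esc}_{q_*}{\sf step}^J{\sf read}$, or $\sigma=t_*$ if
$s_*\notin\Sigma$. If $\gamma_\Sigma\ne1$, append a letter if necessary, so
that $\sigma$ and the reduced form of $\gamma_\Sigma\sigma$ are not
prefix-comparable. Let $E$ be the set of points whose tape at 1 begins with
$\sigma$ and whose stack at $\tau^{-1}$ begins with the record of $\theta$.
Each of these two conditions is equivalent to prescribing its last letter. So
$E$ is a local set. It meets every orbit, because every flow takes every
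letter as a value.

Let $(p,\chi)$ be an entry of $\theta$. Let $\omega$ be the word of main
symbols that checks the record and selects this entry. Choose a symbol $s$
such that $\omega s\sigma$ is reduced, and let $t=(\omega s)^{-1}$. The
letters of $\omega$ on the tape at $t$, and the letters of the record, follow
from $E$ in depth 0. Let $(v_i)$ be the start position at $\tau^{-1}$.
Following (X2) backwards along $\omega$, we deduce $\Phi_i(t,v_i)=1$ for
$i\ne1$, in depth 1. Then (X3) gives $\Phi_1(t,v_1)=0$, and following (X2)
forwards gives the color $\chi$ at $p$. So every entry of $\theta$ is deduced
in depth 2.

Now (a) is clear for $\ell$ and for the colors. For $\Phi_i$ we retrace, in
depth 3, the computation of part 1. If it reaches a survivor $(i',v')$, the
tape $\sigma$ continues it to $m(i',v')$, whose mark is $f(i',v')$. So on $E$
each of these bits has the same value as in $x$.

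For (b), if $\gamma_\Sigma\ne1$ let $A$ prescribe the first letter of $\sigma$
at which it differs from $\gamma_\Sigma\sigma$. Otherwise let $A$ say that
$g_0e^J$ is marked. All the deductions have size polynomial in the length of
the record. \qed

\begin{cor}\label{minimal}
The action of $\Gamma$ on $X$ is minimal and topologically free.
\end{cor}
\pf By Proposition \ref{force}, for each $\gamma\ne1$, every non-empty open
set contains a set $E$ that meets all orbits and is disjoint from $\gamma E$.
\qed

\section{A finite presentation}

Let $S=S(X)$. By Corollary \ref{minimal} and (F4), $S$ is simple and contains
$\Gamma$. The group $\Lambda=V(\Gamma)$ acts on $X\times\C$; let $\Lambda_O$
be its subgroup supported in $O\subseteq\C$. For $A\in\B$ and $v\in V$, let
$p_A(v)$ act as $v$ on $A\times\C$ and trivially elsewhere. These elements
generate a group $W$, which is a direct product of copies of $V$, one for each
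atom of $\B$. Let $\tilde S$ be the quotient of $\Lambda*W$ by the following
relations.

\medskip
\noindent{\bf(R1)} $p_X(v)=v$.

\noindent{\bf(R2)} $\delta p_A(v)\delta^{-1}=p_{\delta A}(v)$, where $\delta$
is a generator of $\Gamma$ and $A,\delta A\in\B$.

\noindent{\bf(R3)} $p_A(V_0)$ commutes with $\Lambda_1$. Here 0 and 1 are
cones.

\medskip
Since $\Lambda_1\cong\Lambda$, facts (F1) and (F3) show that $\tilde S$ is
finitely presented. It has a natural homomorphism to $S$, which we will show
to be an isomorphism.

For a clopen set $O\subseteq\C$, let $L_O\subseteq\tilde S$ be generated by
$\Lambda_O$ and all the $p_A(V_O)$. By (R3) and conjugation in $V$, the groups
$L_O$ and $L_{O'}$ commute whenever $O\cap O'=\emptyset$. We call this {\it
locality}. Since $\gamma=\gamma_O\gamma_{\C\setminus O}$, each $L_O$ is
normalized by $\Gamma$.

A {\it control} is a homomorphism $p:V\to\tilde S$ such that
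$p(V_O)\subseteq L_O$ for all $O$, and such that all the elements
$\bar p(v)=p(v)^{-1}v$ commute with $p(V)$. Then $\bar p$ is a control too. We
write $p\perp q$ if the images of $p$ and $q$ commute, and $p\le q$ if
$p\perp\bar q$. A {\it partition} is a finite family of pairwise orthogonal
controls whose pointwise product is $v\mapsto v$. The products of its
subfamilies form a Boolean algebra of controls. Two controls are {\it
compatible} if they lie in one such algebra. Their meet does not depend on the
partition, since $(p\wedge q)([u,v])=[p(u),q(v)]$ and $V$ is perfect.

\begin{lem}\label{controls}
{\rm(a)} If $p\le q$ and $q\perp r$, then $p\perp r$.

\noindent{\rm(b)} Orthogonal controls are compatible.

\noindent{\rm(c)} Finitely many pairwise compatible controls lie in the
algebra of one partition.

\noindent{\rm(d)} Let $p,q$ be compatible with each member $r$ of a partition.
If $r\wedge p$ is compatible with $r\wedge q$ for every $r$, then $p$ is
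compatible with $q$.
\end{lem}
\pf (a) Generate $V$ by elements supported in proper clopen sets, and let
$v,v'$ be two such generators. Choose $u\in V$ so that $u^{-1}vu$ and $v'$ are
supported in disjoint clopen sets. Since $p\perp\bar q$,
\[ p(v)=u\,p(u^{-1}vu)\,u^{-1}=q(u)\,p(u^{-1}vu)\,q(u)^{-1}. \]
Now $r(v')$ commutes with $q(u)$ by hypothesis, and with $p(u^{-1}vu)$ by
locality.

(b) If $p\perp q$, the elements $(p(v)q(v))^{-1}v$ commute with $p(V)$ and
$q(V)$. They define the third member of a partition.

(c) By induction, suppose that $q_1,\dots,q_m$ lie in one algebra, and that
$p$ is compatible with each $q_j$. The meets of the $q_j$ and $\bar q_j$ give
a homomorphism $h:V^I\to\tilde S$, where $I=\{0,1\}^m$. As $V$ is perfect,
$V^I$ is generated by the diagonal copies of $V$ that correspond to the $q_j$
and $\bar q_j$. The same holds for $V_O^I$.

Let $N$ be generated by the images of all $p\wedge q_j$ and $p\wedge\bar q_j$,
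and define $N'$ in the same way from $\bar p$. By (a), $N$ and $N'$ commute.
So $N\times N'\to NN'$ is a central extension, and $h(V^I)\subseteq NN'$.
Since $H_1(V^I)=H_2(V^I)=0$, the map $h$ has a unique lift
$(h^+,h^-):V^I\to N\times N'$. On the copy of $V$ that corresponds to $q_j$,
the lift is $(p\wedge q_j,\bar p\wedge q_j)$, by uniqueness; likewise for
$\bar q_j$. It follows that $h^\pm(V_O^I)\subseteq L_O$, and that $h^+$ is $p$
on the full diagonal. So the restrictions of $h^+$ and $h^-$ to the factors of
$V^I$ form a partition, whose algebra contains $p$ and all the $q_j$.

(d) By (a) and (b), all the controls $r\wedge p$ and $r\wedge q$ are pairwise
compatible. Apply (c). \qed

Each basic set $\gamma A$, with $A$ a basic set at 1, has an associated
control $\gamma p_A\gamma^{-1}$. By (R2), the control of a value of $\ell(t)$
does not depend on the $P$-coordinate, and that of a value of $y(v)$ does not
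depend on the $F(\Sigma)$-coordinate. Also, the controls of the basic sets in
one translate of $\B$ satisfy all the Boolean identities of that translate. In
the next proof we do not distinguish between basic sets and their controls.

\begin{lem}\label{compatible}
The controls of any two basic sets are compatible.
\end{lem}
\pf We speak of tape sets, color sets and bit sets, according as $\ell$, $y$
or $\Phi$ is prescribed. By Lemma \ref{controls}(c), a control that is
compatible with some pairwise compatible controls is compatible with their
Boolean combinations.

\smallskip
\noindent{\sc Case 1:} A tape set, and a tape set or a color set.
A tape set and a color set lie in a common translate of $\B$. A tape set says
that the flow leads into a given half of the tree of $F(\Sigma)$. So, of two
tape sets, one or its complement is contained in the other or its complement,
by a chain of inclusions within translates of $\B$. Apply Lemma
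\ref{controls}(a) and (b).

\smallskip
\noindent{\sc Case 2:} A bit set $p$ at $(t,v)$, and a tape set $q$ at $t'$.
We use induction on the distance from $t$ to $t'$; the case $t=t'$ is clear.
Let $s$ be the first letter of the path from $t$ to $t'$, and let $r$ be the
set $\ell(t)=s$. By (X2), $r\wedge p$ is a Boolean combination of tape sets,
color sets, and bit sets at $ts$, all in one translate of $\B$. So it is
compatible with $q$. On the other hand, $\bar r$ determines $\ell(t')$ by a
chain, so $\bar r\wedge p$ is orthogonal to $q$ or to $\bar q$. Hence $p$ is
compatible with $q$.

\smallskip
\noindent{\sc Case 3:} Two sets $p,q$, at nodes $v,v'$ of $P$, each of which
is a color set or a bit set at the same $t$. We may assume that the bit sets
prescribe the value 1. Let $r$ be the set $\ell(t)=s$, for a letter $s$. By
Lemma \ref{controls}(d) it suffices to treat $r\wedge p$ and $r\wedge q$. If
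$s\notin\Sigma$ and $p$ or $q$ is a bit set, one of them is trivial.

Otherwise, choose a word $\omega$ of free symbols that leaves head 0 at $v$
and moves head 1 from $v$ to $v'$. Its last symbol lets head 0 test the color
prescribed by $p$ and halt, or continue as the head that occurs in $p$. It
treats head 1 and $q$ in the same way. All the states in $\omega$ are $\star$,
except that the last target is the source of $s$ if $s\in\Sigma$. If
$s\notin\Sigma$ both heads halt, and we choose the last target so that
$\omega s$ is reduced.

The control $r$ is compatible with all basic sets, by Cases 1 and 2. It lies
below each of the tape sets that say that the tape at $t\omega^{-1}$ begins
with $\omega s$. So we may apply (X2) below $r$, one symbol at a time, and
obtain
\[ r\wedge p=r\wedge[\Phi_0(t\omega^{-1},v)=1],\qquad
r\wedge q=r\wedge[\Phi_1(t\omega^{-1},v)=1]. \]
The three controls on the right are pairwise compatible, as the two bit sets
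are at the same point of $\Gamma$. Hence $r\wedge p$ and $r\wedge q$ are
compatible.

\smallskip
\noindent{\sc Case 4:} Bit sets $p$ at $t$ and $q$ at $t'\ne t$. We use
induction on the distance, with Case 3 as the base. Define $r$ as in Case 2.
By (X2), $r\wedge p$ is a Boolean combination of tape sets, color sets, and
bit sets closer to $t'$. So it is compatible with $q$, and with $r\wedge q$.
Below $\bar r$, the letter $\ell(t')$ points towards $t$, and the same
argument applies with $p$ and $q$ exchanged. Apply Lemma \ref{controls}(d).
\qed

Thus the basic controls generate a Boolean algebra in which all the translates
of the rules of $X$ hold. By compactness, these rules present the Boolean
algebra of clopen subsets of $X$. So every clopen set $U\subseteq X$ has a
control $p_U$. This assignment extends the given one on $\B$, respects the
Boolean operations, and satisfies $\gamma p_U\gamma^{-1}=p_{\gamma U}$.

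\begin{pro}\label{presentation}
The map $\tilde S\to S$ is an isomorphism. In particular, $S$ is finitely
presented.
\end{pro}
\pf A {\it frame} is a pair $f=(\gamma,\alpha)$, with $\gamma\in\Gamma$ and
$\alpha$ a cone. For frames $f=(\gamma,\alpha)$ and $f'=(\gamma',\alpha')$
with disjoint cones, and a clopen set $U\subseteq X$, define
\[ t(U;f,f')=(\gamma_\alpha\gamma'_{\alpha'})\;p_U((\alpha\ \alpha'))\;
(\gamma_\alpha\gamma'_{\alpha'})^{-1}\ \in L_{\alpha\cup\alpha'} . \]
Its image in $S$ exchanges $\gamma U\times\alpha$ with
$\gamma'U\times\alpha'$. By locality and the identities in the groups
$p_U(V)$, we have:

\smallskip
\noindent(i) $t$ is multiplicative over disjoint unions in $U$, and
$t(U;f,f')=t(U;f0,f'0)\,t(U;f1,f'1)$, where $f0=(\gamma,\alpha0)$ and so on.

\noindent(ii) $t(U;f,f')=t(U;f',f'')\,t(U;f,f'')\,t(U;f',f'')$, if the three
cones are disjoint.

\smallskip
These elements generate $\tilde S$. Indeed, they generate each $p_U(V)$. With
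$U=X$ they also yield all $\gamma_\alpha\gamma_{\alpha'}^{-1}$, and hence the
quotient $\gamma_{\alpha1}$ of $\gamma_\alpha\gamma_{\alpha'}^{-1}$ by
$\gamma_{\alpha0}\gamma_{\alpha'}^{-1}$. Each of them lies in a conjugate of
some $p_U(V)$, so $\tilde S$ is perfect.

Let $R\ge2$. A {\it descendant} of a word $\alpha$ is obtained by replacing
its first $R$ letters by any word of length $\le2R$. Call two words of length
$\ge3R+2$ {\it far} if no descendant of one is prefix-comparable with a
descendant of the other. If $\alpha$ is not far from a word $\alpha''$ in
$\{0^{6R},1^{6R},(01)^{3R}\}$, then letters $3R+1$ and $3R+2$ of $\alpha$ form
a factor of $\alpha''$. This happens for at most one $\alpha''$. So any two
long words are both far from one of these three. By (i) and (ii), the elements
$t(U;f,f')$ with far cones and arbitrarily small $U$ generate $\tilde S$.

\medskip
\noindent{\sc Claim:} Let $g$ be a word in the generators of $\tilde S$, and
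let $R$ be large enough for $g$. If $f,f'$ have far cones and $U\ne\emptyset$
is small enough, then
\[ g\,t(U;f,f')\,g^{-1}=t(U;gf,gf'). \]
Here $gf=(\gamma''\gamma,\beta)$ if $g$ acts on $\gamma U\times\alpha$ by
$(x,\alpha\xi)\mapsto(\gamma''x,\beta\xi)$.

\smallskip
\noindent Proof of the Claim: We conjugate by one letter of $g$ at a time. For
large $R$, all the cones that arise are descendants of the two original ones.
For small $U$, each set $\gamma U$ or $\gamma'U$ that arises lies in one atom
of $\B$. For a letter in $\Lambda$ the formula follows from locality.

Consider a letter $p_A(v)$, where $v$ maps the current cones $\alpha,\alpha'$
to $\beta,\beta'$ by prefix replacement. The sets $\alpha\cup\beta$ and
$\alpha'\cup\beta'$ are disjoint and do not cover $\C$. So we can write
$v=v_1v_2v_3$, where $v_1$ agrees with $v$ on $\alpha$ and is supported away
from $\alpha'\cup\beta'$, the element $v_2$ agrees with $v$ on $\alpha'$ and
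is supported away from $\alpha\cup\beta$, and $v_3$ is the identity on
$\alpha\cup\alpha'$. By locality, $p_A(v_3)$ commutes with $t(U;f,f')$. Next,
\[ t(U;f,f')=(\gamma\gamma'^{-1})_\alpha\;p_{\gamma'U}((\alpha\ \alpha'))\;
(\gamma\gamma'^{-1})_\alpha^{-1}, \]
and $(\gamma\gamma'^{-1})_\alpha$ commutes with $v_2$ and $p_A(v_2)$. So
$p_A(v_2)$ conjugates $t(U;f,f')$ as $v_2$ does if $\gamma'U\subseteq A$, and
trivially if $\gamma'U\cap A=\emptyset$. The factor $p_A(v_1)$ is handled
symmetrically. This proves the Claim.

\medskip
The same formula holds in $S$, for every $g\in S$, as an identity between
homeomorphisms. So the image of $\tilde S$ is a non-trivial normal subgroup of
$S$, and therefore equals $S$. If $g\in\tilde S$ acts trivially, then $gf=f$
and $gf'=f'$ by topological freeness. By the Claim, $g$ is central. Thus
$\tilde S$ is a perfect central extension of $S$. Since $H_2(S)=0$, its kernel
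is trivial. \qed

\section{The area of a collapse}

Fix a finite presentation of $S$ with the following generators: a generating
set of $V$ as in the proof of Lemma \ref{controls}(a); the elements
$\delta,\delta_0,\delta_1$ for each generator $\delta$ of $\Gamma$; and the
$p_A(v)$, for $A\in\B$ and $v$ a generator of $V$. For a local set $E$ named
$(\gamma,A)$, and a word $u$ in the generators of $V$, we write $p_E(u)$ for
the word $\gamma p_A(u)\gamma^{-1}$. Call a family of relations {\it cheap} if
their areas are polynomially bounded in their lengths. The following relations
are cheap.

\medskip
\noindent{\bf(C1)} The relations within one $p_E(V)$; the relations
$v\,p_E(u)\,v^{-1}=p_E(vuv^{-1})$ and $p_E(u)\,p_{X\setminus E}(u)=u$; and the
change in $p_E(u)$ caused by a renaming.

\noindent{\bf(C2)} The relation $[p_E(u),p_{E'}(u')]=1$, when $u,u'$ are
supported in disjoint cones, or in one of finitely many fixed pairs of
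disjoint clopen sets. Also $[p_E(u),\delta_1]=1$ when $u$ is supported in the
cone 0, and symmetrically.

\medskip
Indeed, (C1) follows from (F1) and from commuting letters past each other. For
(C2), conjugate by a short element of $V$ so that the supports lie in the
cones 0 and 1. By (F1), we can rewrite $u,u'$ cheaply as words of polynomial
length over the generators of $V_0$ and $V_1$. Write $\gamma=\gamma_0\gamma_1$
letter by letter, and cancel $\gamma_1$ across $p_A(u)$; treat $E'$
symmetrically. We now have words over the generators of $L_0$ and of $L_1$,
and these commute pairwise.

For disjoint local sets $E,E'$, let $\|E\perp E'\|$ be the largest area of
$[p_E(v),p_{E'}(v')]$, as $v,v'$ range over the generators of $V$. Write
$\|E\subseteq A\|$ for $\|E\perp X\setminus A\|$.

\begin{lem}\label{area}
If $E\subseteq A$ has a deduction of depth $\le3$ and size $m$, then
$\|E\subseteq A\|\le m^c$.
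\end{lem}
\pf The proof of Lemma \ref{controls}(a) uses each of its two hypotheses a
bounded number of times. Its other steps are cheap. So, for names of length
$\le m$,
\begin{equation}\label{trans}
\|E\perp A'\|\le c\,\big(\|E\subseteq A\|+\|A\perp A'\|\big)+m^c .
\end{equation}
Two disjoint sets named in a common translate of $\B$ have bounded
$\|\cdot\perp\cdot\|$, and a renaming adds only a polynomial term. For a chain
of length $r\le m$ we apply (\ref{trans}) by repeated bisection. This gives
the bound $(2c)^{\lceil\log_2r\rceil}m^c$, which is polynomial. So the Lemma
holds in depth 0.

Now consider one step $A_j,A_{j+1}$, with side conditions $C$, in a deduction
of greater depth. By a relation of bounded area,
$p_{X\setminus A_{j+1}}(v)$ is the product of $p_{X\setminus A_j}(v)$ and a
bounded number of factors $p_Z(v)^{\pm1}$. Here the $Z$ are the atoms, in the
common translate of $\B$, on which $A_j$ and $A_{j+1}$ differ. Each $Z$ is
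disjoint from some $C$. By (\ref{trans}),
\[ \|E\subseteq A_{j+1}\|\le\|E\subseteq A_j\|
+c\max_C\|E\subseteq C\|+m^c . \]
The first term on the right has coefficient 1. So the bound remains
polynomial after summing over $j$, and the Lemma follows by induction on the
depth. \qed

\begin{pro}\label{collapse}
$K_S(n)\le T(cn)^c$.
\end{pro}
\pf Let $w=w_n\cdots w_1$ be non-trivial in $S$. We may assume that each
letter of the form $p_A(v)^{\pm1}$ has $A$ basic at 1, since the other
generators are fixed words in the remaining ones. Choose a point $(x,\xi)$
that $w$ moves. Take a prefix $\alpha$ of $\xi$ of length $O(n)$, long enough
that for every $j$ the word $w_j\cdots w_1$ acts by
\[ (x,\alpha\xi')\mapsto(\gamma_jx,\alpha_j\xi')\qquad(\xi'\in\C), \]
with $\alpha_j$ non-empty. Here $\gamma_j$ is the word of length $\le j$
formed by the labels applied so far. If $\alpha_n=\alpha$ then
$\gamma_n\ne1$. If $\alpha_n\ne\alpha$, we can append a letter to $\alpha$ so
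that the cones $\alpha$ and $\alpha_n$ are disjoint.

Apply Proposition \ref{force} to $x$, the points $\gamma_j^{-1}$, and
$\gamma=\gamma_n$. We obtain a local set $E$. Below, all areas are bounded by
$T(cn)^c$.

Fix non-commuting $u,u'\in V$, and let $u_\beta$ be the copy of $u$ in the
cone $\beta$. For each $j$ we derive
\[ w_{j+1}\;p_{\gamma_jE}(u_{\alpha_j})\;w_{j+1}^{-1}
=p_{\gamma_{j+1}E}(u_{\alpha_{j+1}}). \]
For a letter of $V$ or of $\Gamma$ this is (C1). For $\delta_0$ and $\delta_1$
it follows from (C2) and $\delta=\delta_0\delta_1$. For a letter $p_A(v)$, the
set $\gamma_jE$ lies in $X\setminus A$ or in $A$, and Lemma \ref{area} applies
to that inclusion. In the first case the letter commutes with
$p_{\gamma_jE}(u_{\alpha_j})$. In the second case we use
$p_A(v)=v\,p_{X\setminus A}(v)^{-1}$. Inverse letters are treated alike.

Combining these relations and using the relator $w$ twice, we get
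\[ p_E(u_\alpha)=p_{\gamma_nE}(u_{\alpha_n}). \]
The right side commutes with $p_E(u'_\alpha)$. If the two cones are disjoint,
this is (C2). Otherwise it follows from Proposition \ref{force}(b), Lemma
\ref{area} and (\ref{trans}). Hence $p_E([u,u']_\alpha)=1$.

Let $E$ be named $(\gamma,A)$; then $A\ne\emptyset$. Conjugating by
$\gamma^{-1}$, and by a short element of $V$ that maps $\alpha$ to the cone 0,
we get $p_A([u,u']_0)=1$. This is one of finitely many fixed non-trivial
elements of $S$. As $S$ is simple, each generator is a bounded product of
conjugates of this element, its inverse, and relators. \qed

\noindent{\bf Proof of Theorem \ref{main2}.} \ The group $G$ is recursively
presented and has a witness system of size $O(T)$. If $G$ is finitely
presented take $H=G$. Otherwise take $H$ from Proposition \ref{higman}. Then
$G\subseteq H\subseteq\Gamma\subseteq S$. The group $S$ is simple by Corollary
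\ref{minimal} and (F4), and finitely presented by Proposition
\ref{presentation}. The bounds follow from Proposition \ref{collapse}.

For the converse, a word $w$ is non-trivial in $S$ iff the relator $w$ kills
all the generators. If $|w|\le n$ and $w\ne1$, each generator has a van Kampen
diagram with at most $K_S(n)$ cells, each of perimeter $O(n)$. So it is a
product of at most $K_S(n)$ conjugates of relators and their inverses, with
conjugators of length $O(nK_S(n))$. These products can be guessed, and checked
by free reduction. Passing to a finitely generated subgroup changes word
lengths only linearly. \qed

\noindent{\bf Proof of Theorem \ref{main1}.} \ Statement (2) implies (1) by
the converse in Theorem \ref{main2}. Statement (3) implies (1), since a word
problem in coNP passes to finitely generated subgroups.

Assume (1). By \cite{BiCirc} there is a finitely presented group $G_0$, with
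word problem in coNP, such that for some constant $k$ the circuit equivalence
problem reduces in polynomial time to the conjunction of $k$ instances of that
word problem. So the word problem of $G_0^{\,k}$ is coNP-complete with respect
to many-to-one reduction. By Theorem \ref{main2}, $G\times G_0^{\,k}$ embeds
into a finitely presented simple group $S$ with polynomially bounded $K_S$.
The word problem of $S$ is in coNP by the converse in Theorem \ref{main2}, and
it is coNP-hard because $S$ contains $G_0^{\,k}$. So $S$ satisfies both (2)
and (3). \qed

\end{document}
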